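\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=32mm]{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\KS}{\mathsf{KS}}
\newcommand{\spn}{\mathrm{sp}}
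\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Stable classification of topologically isotopic diffeomorphisms]{The stable smooth classification of topologically isotopic diffeomorphisms of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact orientable $4$-manifold with fundamental group $\pi$. If the universal cover of $X$ is not spin, we prove that topologically isotopic diffeomorphisms of $X$ become smoothly isotopic after adding copies of $S^2\times S^2$, with no restriction on $\pi$. For every $X$, we show that the stable smooth isotopy classes of topologically trivial diffeomorphisms form a quotient of $H_2(\pi;\Z/2)$. When the universal cover is spin, we prove that this quotient is the whole group for large classes of manifolds. These include the $2$-handlebodies and the closed aspherical manifolds whose fundamental group is torsion-free and satisfies the Farrell--Jones conjecture.
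\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth, compact, connected, oriented $4$-manifold with fundamental group $\pi$. Its \emph{stabilisations} are the manifolds $X_k:=X\#W_k$, where $W_k:=k(S^2\times S^2)$. Stabilising erases many of the differences between the smooth and topological categories. For example, by Wall~\cite{Wal64b} and Gompf~\cite{Gom84}, closed orientable $4$-manifolds that are homeomorphic have diffeomorphic stabilisations.

To stabilise a diffeomorphism, one smoothly isotopes it to fix a ball, forms the connected sum in that ball, and extends by the identity. This may be repeated, and the outcome depends on choices. Two diffeomorphisms are \emph{stably smoothly isotopic} if they have smoothly isotopic stabilisations. For closed $X$, topologically isotopic diffeomorphisms are stably smoothly isotopic when $\pi$ is trivial~\cite{Kre79,Qui86,GGHKP} or free~\cite{KK24,Gab22}. Orson--Powell--Randal-Williams~\cite[Corollary~E]{OPRW} reached the same conclusion when $H_1(\pi;\Z)$ has no $2$-torsion, $\mathrm{Wh}_2(\pi)=0$, and the $L$-theory assembly map vanishes on $H_2(\pi;\Z_{(2)})$. They disproved the analogous statement for pseudo-isotopy, and asked what happens for isotopy in general~\cite[Question~1.1]{OPRW}. Galvin--Orson--Powell~\cite{GOP} recall this open problem as the starting point of their work on surfaces. We study it in the following form.

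\begin{question}\label{q:main}
For which $X$ are topologically isotopic diffeomorphisms stably smoothly isotopic? When they need not be, how are they classified?
\end{question}

Our first result makes no assumption on the fundamental group.

\begin{thmx}\label{thm:A}
If the universal cover of $X$ is not spin, then topologically isotopic diffeomorphisms of $X$ are stably smoothly isotopic.
\end{thmx}

Call a diffeomorphism $f$ of $X_k$ \emph{topologically trivial} if there is a topological isotopy $F$ from the identity to $f$. Such an isotopy has a Kirby--Siebenmann invariant $\KS(F)\in H_2(X_k;\Z/2)$, introduced in~\cite{OPRW}. Let $c\colon X_k\to B\pi$ classify the universal cover. The classes $c_*\KS(F)$, for $F$ a \emph{loop} of homeomorphisms of some $X_k$ with $k\geq1$, form a subgroup $I(X)$. Set
\[
\cE(X):=H_2(\pi;\Z/2)/I(X)\qquad\text{and}\qquad \kappa(f):=[c_*\KS(F)]\in\cE(X).
\]

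\begin{thmx}\label{thm:B}
For $k\geq1$, topologically trivial diffeomorphisms $f$ and $g$ of $X_k$ are stably smoothly isotopic if and only if $\kappa(f)=\kappa(g)$. For $k\geq48$, the invariant $\kappa$ takes every value in $\cE(X)$.
\end{thmx}

Thus $\cE(X)$ is the group of stable smooth isotopy classes of topologically trivial diffeomorphisms. It remains to compute it when the universal cover is spin. Let $\LL$ be the $4$-periodic quadratic $L$-theory spectrum of $\Z$. Call $\pi$ \emph{admissible} if it has no element of order two and the assembly map
\[
H_6(B\pi;\LL)\to L_6^h(\Z\pi)
\]
is injective after localising at $2$. Every torsion-free group that satisfies the $L$-theoretic Farrell--Jones conjecture is admissible. This covers torsion-free hyperbolic and $\mathrm{CAT}(0)$ groups~\cite{BL12}, and conjecturally all torsion-free groups.

\begin{thmx}\label{thm:C}
Suppose that the universal cover of $X$ is spin, and that one of the following holds.
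\begin{enumerate}[label=(\roman*)]
\item\label{C1} The group $\pi$ is admissible, $\partial X$ is nonempty and connected, and $\pi_1(\partial X)\to\pi$ is onto.
\item\label{C2} The group $\pi$ is admissible, $X$ is closed, and $H^i(\pi;\Z\pi)=0$ for $i\leq3$.
\item\label{C3} The group $\pi$ has a classifying space of dimension at most $3$, there is no $2$-torsion in $H_2(\pi;\Z)$, and $\partial X\neq\emptyset$.
\end{enumerate}
Then $\cE(X)=H_2(\pi;\Z/2)$. If instead $X$ is closed and $\pi$ is as in \ref{C3}, then $I(X)$ has order at most two.
\end{thmx}

Together the theorems give a complete answer to Question~\ref{q:main} for the following manifolds.

\begin{corollary}\label{cor:main}
Let $\pi$ be torsion-free and satisfy the Farrell--Jones conjecture. Suppose that $X$ is a $2$-handlebody, or that $X$ is closed and $\pi$ is a duality group of dimension at least $4$. Then for $k\geq48$ the topologically trivial diffeomorphisms of $X_k$, up to stable smooth isotopy, form the group
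\[
\cE(X)=\begin{cases}H_2(\pi;\Z/2)&\text{if the universal cover of $X$ is spin,}\\ 0&\text{otherwise.}\end{cases}
\]
\end{corollary}

For example, $\cE(X)=H_2(X;\Z/2)$ for every closed orientable hyperbolic $4$-manifold, and the topologically trivial diffeomorphisms of $T^4\#W_{48}$ fall into exactly $64$ stable smooth isotopy classes. By Theorem~\ref{thm:A}, all these distinctions disappear if one also adds a single copy of $\CP^2$, or of the twisted $S^2$-bundle over $S^2$.

\begin{remark}
Theorem~\ref{thm:B} gives a positive answer whenever $H_2(\pi;\Z/2)=0$, for instance for all groups of odd order, with no condition on $\mathrm{Wh}_2(\pi)$. Beyond this, we do not determine $I(X)$ for manifolds with spin universal cover that fall outside Theorem~\ref{thm:C}. In particular we do not treat groups with $2$-torsion in that case.
\end{remark}

\subsection*{Outline of the proof}
\begin{itemize}[leftmargin=*]
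\item In Section~\ref{sec:KS} we recall $\KS$, and control the choices involved in stabilising.
\item In Section~\ref{sec:realise} we construct isotopies with prescribed $\KS$, by sliding a nonsmoothable summand over a surface.
\item In Section~\ref{sec:AB} we deduce Theorems~\ref{thm:A} and~\ref{thm:B}.
\item In Section~\ref{sec:double} we turn a loop of homeomorphisms into a closed $6$-manifold and study its chain complex. This suffices for case \ref{C3} of Theorem~\ref{thm:C}.
\item In Section~\ref{sec:L} we show that, for admissible groups, an $L$-theory which remembers spin structures detects the Kirby--Siebenmann class of such a $6$-manifold.
\item In Section~\ref{sec:C} we complete the proof of Theorem~\ref{thm:C}.
\end{itemize}

\subsection*{Discussion of the proof}

By~\cite[Theorem~F]{OPRW}, every class is stably the invariant of a topological \emph{pseudo}-isotopy. We do not try to straighten these pseudo-isotopies, but build isotopies directly. Sliding an $E_8$ summand around a loop is not a smooth operation, whereas sliding a $K3$ summand is; compare Kreck's use of these summands in~\cite{Kre84}. We express the \emph{square} of the first kind of slide as a product of three slides of the second kind. The same formula shows that the Chern manifold $*\CP^2$ and $\CP^2$ have the same squared slides, and this is the source of Theorem~\ref{thm:A}.

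Theorem~\ref{thm:C} is a Rochlin theorem for families of $4$-manifolds over $S^2$. In low cohomological dimension, higher signatures are enough to prove it. In general they are not, because the Kirby--Siebenmann class also depends on torsion classes and on Arf invariants in $H_4(\pi;\Z/2)$. Nor is there a normal map whose surgery obstruction one could use. We work instead with Weiss's $L$-theory of chain bundles~\cite{Wei85}. Our excision argument adapts that for visible $L$-theory~\cite{Wei92}, in the form given by Lurie~\cite{Lur11}.

\subsubsection*{Conventions}
\begin{itemize}[leftmargin=*]
\item Homeomorphisms preserve orientation. Homeomorphisms and isotopies are rel.\ boundary.
\item The (co)homology of spaces has $\Z/2$-coefficients unless others are displayed.
\item For a closed $4$-manifold $Z$, the complement of an open ball is denoted by $Z^\circ$.
\item The letter $M$ denotes a smooth, compact, connected, oriented $4$-manifold.
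\end{itemize}

\section{The Kirby--Siebenmann invariant of an isotopy}\label{sec:KS}

By an \emph{isotopy of $M$} we mean a path $F=(f_t)$ in $\Homeo_\partial(M)$ such that $f_0=\Id$ and $f_1$ is a diffeomorphism. It is a \emph{loop} if $f_1=\Id$. Up to homotopy, an isotopy is the same as a topological $M$-bundle $E\to D^2$, trivialised along $\partial M$, together with an identification of $E|_{S^1}$ with the mapping torus of $f_1$. These data smooth $\partial E$, and
\[
\KS(F)\in H_2(E)=H_2(M)
\]
is the Poincar\'e dual of the Kirby--Siebenmann class $\ks(E,\partial E)\in H^4(E,\partial E)$. It is invariant under homotopy rel.\ endpoints and vanishes on smooth isotopies. By naturality of $\ks$~\cite[Essay~IV]{KS77}, it is compatible with conjugation by diffeomorphisms and with extension by the identity.

\begin{theorem}[{\cite[Section~2 and Corollary~C]{OPRW}}]\label{thm:OPRW}
The invariant $\KS$ is additive under composition of isotopies. If $\KS(F)=0$, then $f_1$ is stably smoothly isotopic to the identity.
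\end{theorem}

The second assertion rests on work of Gabai~\cite{Gab22} and Galvin--Nonino~\cite{GN25}.

Fix a smooth ball $B$ in the interior of $M$, and call an isotopy \emph{based} if it fixes $B$ pointwise. A based isotopy extends by the identity to an isotopy $F\#\Id$ of $M\#W_j$ with the same invariant.

\begin{lemma}\label{lem:based}
Every isotopy can be made based by composing it with a smooth isotopy and applying a homotopy rel.\ endpoints.
\end{lemma}

\begin{proof}
The spaces of smooth and of locally flat embeddings $D^4\to M$ are equivalent to the frame bundles with fibres $\mathrm{O}(4)$ and $\mathrm{Top}(4)$. Since $\mathrm{Top}(4)/\mathrm{O}(4)$ is simply connected~\cite[Theorem~8.7A]{FQ}, the path $f_t|_B$ is homotopic rel.\ endpoints to a path of smooth embeddings. Extend that path to a smooth isotopy $(g_t)$ of $M$. Then $g_t^{-1}f_t|_B$ is a null-homotopic loop of embeddings, and parametrised isotopy extension finishes the proof.
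\end{proof}

\begin{lemma}\label{lem:choices}
Let $M=X_k$ with $k\geq1$, and let $f$ and $g$ be the endpoints of based isotopies of $M$. If $f$ and $g$ have smoothly isotopic stabilisations on $M\#W_j$, then $f\#\Id_{W_j}$ and $g\#\Id_{W_j}$ are smoothly isotopic.
\end{lemma}

\begin{proof}
Two stabilisations of one diffeomorphism differ by sliding the new summands around framed loops. So $(g^{-1}f)\#\Id$ is smoothly isotopic to a slide $p$ of the $j$ summands, along framed loops representing $\gamma_1,\dots,\gamma_j\in\pi$. In particular $p$ is freely homotopic to the identity, so it acts on $\pi_2(M\#W_j)$ as multiplication by some $z\in\pi$.

Each $S^2\times S^2$ summand contributes a free summand $(\Z\pi)^2$ to $\pi_2$. The map $p$ acts trivially on the one coming from a summand of $M$, so $z=1$. It multiplies the basis of the $i$th new one by $\gamma_i^{\pm1}$, so $\gamma_i=1$. Hence $p$ is a product of Dehn twists on the necks of the new summands. Each of these is smoothly trivial, because rotating one factor of $S^2\times S^2$ gives a circle action whose derivative at a fixed point generates $\pi_1(\mathrm{SO}(4))$.
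\end{proof}

For $k\geq1$ let $\Lambda_k\subseteq H_2(X_k)$ be the subgroup of invariants of loops. Lemma~\ref{lem:based} converts a loop into a based isotopy whose endpoint is smoothly isotopic to the identity. By Lemma~\ref{lem:choices} the endpoint remains so after stabilising. Thus $\Lambda_k\subseteq\Lambda_{k+1}$. We write $\Lambda:=\bigcup_k\Lambda_k$, so that $I(X)=c_*\Lambda$ is indeed a subgroup.

\section{Realising the invariant by sliding summands}\label{sec:realise}

We use two facts about a closed, simply connected $4$-manifold $Z$.

\begin{theorem}\label{thm:sc}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{sc1} \textup{(Perron, Quinn \cite{Per86,Qui86,GGHKP}; see \cite[Corollary~C]{OP}.)} Homeomorphisms of $Z^\circ$ that agree on $H_2(Z;\Z)$ are topologically isotopic.
\item\label{sc2} \textup{(Wall \cite{Wal64a}.)} If $Z=Z'\#W_1$, with $Z'$ smooth and indefinite, then every isometry of $H_2(Z;\Z)$ is induced by a diffeomorphism of $Z^\circ$.
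\end{enumerate}
\end{theorem}

\subsection{Squares of slides}

Let $V$ be a closed, oriented, simply connected topological $4$-manifold, equipped with a homeomorphism from $V\#V$ to a smooth manifold $K$. Put $Z:=K\#K$. We use three examples, of which the first two come from Freedman's classification~\cite{Fre82}.
\begin{enumerate}[label=(\alph*)]
\item\label{Va} The manifold $V$ is the connected sum of the $-E_8$ manifold with $W_2$, and $K=K3\#W_1$.
\item\label{Vb} The manifold $V$ is $*\CP^2$ and $K=2\CP^2$, with a homeomorphism matching the standard bases of $H_2(-;\Z)$.
\item\label{Vc} The manifold $V$ is $\CP^2$ and $K=2\CP^2$, with the identity map.
\end{enumerate}
In \ref{Va} and \ref{Vb} we have $\ks(V)=1$.

Let $H$ be a connected smooth $1$-handlebody in the interior of $M$, containing the ball $B$ in its interior, and put $\Gamma:=\pi_1(H,B)$. Choose disjoint smooth balls $B_{12},B_{34}$ inside $B$. Choose disjoint, smooth, orientation-preserving embeddings $e_1,\dots,e_4$ of $D^4$, the first two into the interior of $B_{12}$ and the last two into that of $B_{34}$. Replace each $e_i(D^4)$ by a copy $V_i^\circ$ of $V^\circ$. The given homeomorphism identifies the modified $B_{12}$ and $B_{34}$ with $K^\circ$, and so identifies the modified $B\subseteq H\subseteq M$ with the smooth manifolds $Z^\circ\subseteq H\#Z\subseteq M\#Z$. Collapsing each $V_i^\circ$ to the cone on its boundary gives a map $q\colon M\#Z\to M$.

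A loop of smooth embeddings $\bigsqcup_4D^4\to H$ based at $(e_1,\dots,e_4)$ extends to an ambient isotopy of $H$. Its endpoint fixes the four balls, and so determines a homeomorphism of $H\#Z$. The homomorphism $\pi_1(\Emb(\bigsqcup_4D^4,H))\to\Gamma^4$ is onto, with kernel generated by rotations of the balls. A rotation gives a homeomorphism supported in $Z^\circ$ that acts trivially on homology. By Theorem~\ref{thm:sc}\,\ref{sc1} we therefore obtain a homomorphism
\[
P\colon\Gamma^4\to\pi_0\Homeo_\partial(H\#Z),
\]
where loops are composed in the same order as maps.

\begin{lemma}\label{lem:square}
Let $\omega\in\Gamma$ be a product of squares. In example \ref{Va}, the class $P(\omega,1,1,1)$ contains a diffeomorphism. In examples \ref{Vb} and \ref{Vc}, the two classes $P(\omega,1,1,1)\in\pi_0\Homeo_\partial(H\#4\CP^2)$ are equal.
\end{lemma}

\begin{proof}
It suffices to treat $\omega=g^2$. Slide the whole of $B_{12}$ around $g$, keeping $B_{34}$ fixed. The resulting diffeomorphism of $H$ can be taken to be the identity near $B_{12}\cup B_{34}$. So it determines a \emph{diffeomorphism} $h$ of $H\#Z$, and $[h]=P(g,g,1,1)$.

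Choose smooth isotopies of $B$ that end by permuting the $e_i$ according to the transpositions $(2\,3)$ and $(1\,3)$. Their endpoints determine homeomorphisms $s$ and $t$ of $Z^\circ$, which permute the $V_i^\circ$. Conjugation by $s$ or $t$ permutes the arguments of $P$ in the same way. In $\Gamma^4$ we have
\[
(g^2,1,1,1)=(g,g,1,1)\,(g,1,g,1)\,(1,g,g,1)^{-1},
\]
and hence
\begin{equation}\label{eq:square}
P(g^2,1,1,1)=[\,h\circ shs^{-1}\circ th^{-1}t^{-1}\,].
\end{equation}
In example \ref{Va}, Theorem~\ref{thm:sc} shows that $s$ and $t$ are topologically isotopic to diffeomorphisms of $Z^\circ$. This proves the first claim. In examples \ref{Vb} and \ref{Vc} the map $h$ is the same. The two versions of $s$ induce the same map on $H_2(Z;\Z)$, so they are topologically isotopic, and likewise for $t$. The second claim now follows from \eqref{eq:square}.
\end{proof}

\subsection{Sliding across a disc}

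\begin{proposition}\label{prop:disc}
Suppose that $\ks(V)=1$. Let $d\colon(D^2,S^1,1)\to(M,H,B)$ be a map with boundary $\omega\in\Gamma$, and let $f$ be a diffeomorphism of $H\#Z$ representing $P(\omega,1,1,1)$. Then there is an isotopy $F$ of $M\#Z$, ending at the extension of $f$ by the identity, such that $q_*\KS(F)\in H_2(M)$ maps to $[d]\in H_2(M,H)$.
\end{proposition}

\begin{proof}
By general position we may assume that $d$ misses the images of $e_2,e_3,e_4$. Thicken $d$ to a smooth family of embeddings $e_1^y\colon D^4\to M$, for $y\in D^2$, that miss these images, with $e_1^1=e_1$ and with image in $H$ when $y\in S^1$. In each fibre of $M\times D^2\to D^2$, replace the images of $e_1^y,e_2,e_3,e_4$ by copies of $V^\circ$. We obtain a bundle with fibre $M\#Z$,
\[
E=E_0\cup\bigsqcup_{i=1}^4(V_i^\circ\times D^2)\to D^2,
\]
where $E_0$ is a smooth submanifold of $M\times D^2$.

Write $\partial E=A\cup A'$, where $A:=((M\sm\mathring H)\times S^1)\cup(\partial M\times D^2)$. The remainder $A'$ is an $(H\#Z)$-bundle over $S^1$ with monodromy $P(\omega,1,1,1)$. Identify $A'$, rel.\ boundary, with the mapping torus of $f$. This defines the isotopy $F$.

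Under Poincar\'e duality, the map $H_2(E)\to H_2(E,A')$ corresponds to $H^4(E,\partial E)\to H^4(E,A)$. So the image of $\KS(F)$ in $H_2(E,A')$ is dual to $\ks(E,A)$, which involves only the smoothing near $A$. That smoothing extends over $E_0$. Hence $\ks(E,A)$ is the image of
\[
\ks(E,E_0)\in H^4(E,E_0)=\bigoplus_{i=1}^4H^4(V_i^\circ\times D^2,S^3\times D^2)=(\Z/2)^4,
\]
and every coordinate of this class is $\ks(V)=1$. The image of $\KS(F)$ in $H_2(E,A')$ is therefore $\sum_i[\{v_i\}\times D^2]$, for interior points $v_i\in V_i^\circ$.

Finally, collapse the $V_i^\circ$ fibrewise and project to $M$. This gives a map $(E,A')\to(M,H)$ that restricts to $q$ on the fibre over $1$. It takes $\{v_1\}\times D^2$ to $d$ and the other three discs into $B$.
\end{proof}

\begin{corollary}\label{cor:realise}
Let $x\in H_2(M)$.
\begin{enumerate}[label=(\roman*)]
\item\label{R1} For $Z=2(K3\#W_1)$, there is an isotopy $F$ of $M\#Z$ with $q_*\KS(F)=x$. If $x$ is spherical, then $F$ can be chosen to be a loop.
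\item\label{R2} For $Z=4\CP^2$, there is a loop $F$ on $M\#Z$ with $q_*\KS(F)=x$.
\end{enumerate}
\end{corollary}

\begin{proof}
Represent $x$ by a map from a closed, connected, nonorientable surface. This surface is a wedge of circles with a $2$-cell $d$ attached along $\omega=g_1^2\cdots g_r^2$. Arrange that the wedge is embedded, and let $H$ be a regular neighbourhood of it. The map $H_2(M)\to H_2(M,H)$ is injective and sends $x$ to $[d]$. So the first part of \ref{R1} follows from Lemma~\ref{lem:square} and Proposition~\ref{prop:disc}, applied to example \ref{Va}. If $x$ is spherical, take instead $H$ to be a ball, $\omega=1$, and $f=\Id$.

For \ref{R2}, first construct the bundle $E$ above using example \ref{Vc}. It is a smooth bundle over $D^2$. Its monodromy around $S^1$ is thus a diffeomorphism $f$ of $H\#Z$ that is smoothly isotopic to the identity on $M\#Z$. By Lemma~\ref{lem:square}, $f$ also represents $P(\omega,1,1,1)$ for example \ref{Vb}. Apply Proposition~\ref{prop:disc} to that example, and compose the resulting isotopy with the inverse of the smooth one.
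\end{proof}

\section{Proving Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

Let $Z=2(K3\#W_1)$. By Gompf~\cite{Gom91}, $K3\#\ol{K3}$ is diffeomorphic to $W_{22}$, so $\ol Z\#Z$ is diffeomorphic to $W_{48}$. We apply Corollary~\ref{cor:realise}\,\ref{R1} to $M=X_k\#\ol Z$. For each $x\in H_2(X_k)$ we obtain an isotopy $F$ of $X_k\#W_{48}$ with
\begin{equation}\label{eq:48}
\KS(F)=x+z\qquad\text{for some }z\in H_2(W_{48}),
\end{equation}
and $F$ is a loop if $x$ is spherical.

\begin{lemma}\label{lem:spherical}
For every $k$, the kernel of $c_*\colon H_2(X_k)\to H_2(\pi;\Z/2)$ is contained in $\Lambda$.
\end{lemma}

\begin{proof}
Let $a$ be a standard basis element of $H_2(W_k)$, and let $a'$ be one belonging to the last summand of $W_{k+1}$. By \eqref{eq:48} there is a loop $F$ on $X_{k+1}\#W_{48}$ with $\KS(F)=a'+z$. By Theorem~\ref{thm:sc}\,\ref{sc2} there is a diffeomorphism $\psi$, supported in $W_{k+1}^\circ$, with $\psi_*a'=a'+a$. It fixes $z$, so
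\[
a=\KS(\psi F\psi^{-1})-\KS(F)\in\Lambda.
\]
Thus $H_2(W_k)\subseteq\Lambda$ for all $k$. Now \eqref{eq:48} shows that $\Lambda$ contains every spherical class. These classes make up the kernel of $c_*$, since $B\pi$ is obtained from $X_k$ by attaching cells of dimension at least $3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Two isotopies with the same endpoint differ by a loop, so $\kappa$ is well defined. By Lemma~\ref{lem:based} we may assume that $f$ and $g$ are the endpoints of based isotopies $F$ and $G$.

If $f$ and $g$ are stably smoothly isotopic, then by Lemma~\ref{lem:choices} some $(G^{-1}F)\#\Id$ can be completed to a loop by a smooth isotopy. Hence $\kappa(f)=\kappa(g)$.

Conversely, suppose that $\kappa(f)=\kappa(g)$. By Lemma~\ref{lem:spherical} we have $\KS(G^{-1}F)\in\Lambda$. After stabilising, we may compose with a loop to obtain an isotopy with vanishing invariant that ends at $(g^{-1}f)\#\Id$. By Theorem~\ref{thm:OPRW} and Lemma~\ref{lem:choices}, the maps $f\#\Id_{W_j}$ and $g\#\Id_{W_j}$ are smoothly isotopic for some $j$.

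Finally, $c_*\colon H_2(X)\to H_2(\pi;\Z/2)$ is onto, so \eqref{eq:48} realises every element of $\cE(X)$ when $k\geq48$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By hypothesis $w_2(X)$ is nonzero on some sphere. Sweeping a trivial circle across this sphere changes its framing, so the two surgeries on the circle give diffeomorphic results; see~\cite[Section~5.2]{GS99}. That is, $X\#W_1\cong X\#\CP^2\#\ol{\CP}{}^2$. Hence $X_4\cong M\#4\CP^2$, where $M=X\#4\ol{\CP}{}^2$. Corollary~\ref{cor:realise}\,\ref{R2} now gives $I(X)=H_2(\pi;\Z/2)$, so $\cE(X)=0$.

Let $f$ and $g$ be topologically isotopic diffeomorphisms of $X$. After smooth isotopies, we may assume that $g$ fixes $B$ and that $g^{-1}f$ is the endpoint of a based isotopy. By Theorem~\ref{thm:B} and Lemma~\ref{lem:choices}, applied on $X_1$, some $(g^{-1}f)\#\Id_{W_j}$ is smoothly isotopic to the identity.
\end{proof}

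\section{The twisted double associated with a loop}\label{sec:double}

Let $c\colon M\to B\pi$ be a map such that $w_2(M)=c^*w$ for some $w\in H^2(\pi;\Z/2)$. Let $F$ be a loop on $M$ for which the track of a point is null-homotopic. These assumptions hold for every loop on $M=X_k$ when $k\geq1$ and the universal cover is spin. Indeed, the track acts trivially on $\pi_2(X_k)$, which has a free summand.

The loop defines a homeomorphism $\phi$ of $M\times S^1$ that fixes $M\times\{1\}$ and $\partial M\times S^1$. Glue two copies $U_+,U_-$ of $M\times D^2$ along their boundaries by $\phi\cup\Id_{\partial M\times D^2}$. The result is a closed oriented topological $6$-manifold $E_F$.

\begin{lemma}\label{lem:double}
The two inclusions $M\simeq U_\pm\subseteq E_F$ are homotopic, the map $c$ extends over $E_F$, and
\[
c_*\KS(F)=c_*(\ks(E_F)\cap[E_F]).
\]
If $\partial M\neq\emptyset$, then $w_2(E_F)=c^*w$. If $M$ is closed, then $w_2(E_F)=c^*w+\varepsilon(F)\,a$, where $a$ is dual to $M\times\{0\}$ and $\varepsilon(F)\in\Z/2$. The function $\varepsilon$ is additive and vanishes on based loops.
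\end{lemma}

\begin{proof}
Both inclusions are homotopic to that of $M\times\{1\}$. The manifold $E_F$ is built from $U_+$ using handles of index at least $3$ and, when $M$ is closed, one $2$-handle attached along the track of a point. So $c$ extends. The class $\ks(E_F)$ is the image of $\ks(E_F,U_+)=\ks(U_-,\partial U_-)$, where $\partial U_-$ has the smoothing coming from $U_+$. This is the class that defines $\KS(F)$.

The difference $w_2(E_F)-c^*w$ vanishes on $U_+$, so it comes from $H^2(E_F,U_+)\cong H_4(M)$. This gives both formulae for $w_2$. When $M$ is closed, $E_F$ is an $M$-bundle over $S^2$ that admits a section. Since $c^*w$ vanishes on spheres, $\varepsilon(F)$ is the value of $w_2(E_F)$ on any section. The last assertion follows.
\end{proof}

\subsection{Groups of dimension at most three}

The next lemma is an equivariant form of the multiplicativity of the signature for bundles over $S^2$.

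\begin{lemma}\label{lem:higher}
Let $M$ be closed. Then $\langle\mathcal{L}_1(E_F)\cup c^*u,[E_F]\rangle=0$ for all $u\in H^2(\pi;\Q)$, where $\mathcal{L}_1$ is the Hirzebruch class.
\end{lemma}

\begin{proof}
We first show that the symmetric signature~\cite{Ran80} of $E_F$ vanishes in $L^6(\Q\pi)$. Use chains with $\Q\pi$-coefficients, and let $C:=C_*(\partial U_+)=C_*(M)\otimes C_*(S^1;\Q)$. The manifolds $U_\pm$ give algebraic null-cobordisms $C\to P_\pm$. The projection $C_*(S^1;\Q)\to\Q[1]$ is also a null-cobordism, because $\Q[1]$ has no nonzero $1$-dimensional symmetric structure. Tensoring it with $C_*(M)$ gives a third null-cobordism $C\to P_0$, whose underlying map is the quotient by $C_*(M\times\{1\})$.

Both maps $C_*(M\times\{1\})\to P_\pm$ are equivalences. Hence so are the maps $C\to P_\pm\oplus P_0$, which means that the unions $P_\pm\cup_C-P_0$ are contractible. Thus
\[
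[P_+\cup_C-P_-]=[P_+\cup_C-P_0]+[P_0\cup_C-P_-]=0.
\]

A nonzero multiple of $E_F$ is bordant over $B\pi$ to a smooth manifold. For a smooth manifold, the image of the symmetric signature in $K_0(C^*_{\max}\pi)$ is the index of the signature operator~\cite{KM85}. By Hanke--Schick~\cite[Theorem~1.2]{HS08}, a class in $K_0(B\pi)$ with vanishing index has a Chern character that pairs trivially with $H^2(\pi;\Q)$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:lowdim}
Suppose that $B\pi$ can be chosen of dimension at most $3$, and that $H_2(\pi;\Z)$ has no $2$-torsion. If $M$ is closed and $\varepsilon(F)=0$, then $c_*\KS(F)=0$.
\end{proposition}

\begin{proof}
Every class in $H^2(\pi;\Z/2)$ lifts to some $u\in H^2(\pi;\Z)$. By cellular approximation, $u$ is induced by a map $g\colon B\pi\to S^2$. Replace $B\pi$ by a finite simplicial subcomplex containing $c(E_F)$, and make $g$ simplicial. The preimage of an open $2$-simplex then has the homotopy type of a graph, so $w$ vanishes on it.

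By a small perturbation, make $g\circ c$ topologically transverse~\cite[Section~9.5]{FQ} to a point of this simplex. The preimage is a closed $4$-manifold $Y\subseteq E_F$ with trivial normal bundle, and $w_2(Y)=c^*w|_Y=0$. Its signature vanishes by Lemma~\ref{lem:higher}. For a spin $4$-manifold, $\ks$ is one eighth of the signature modulo $2$~\cite[Section~10.2]{FQ}. So $\langle u,c_*\KS(F)\rangle=\ks(Y)=0$.
\end{proof}

\subsection{Splitting the chain complex}

For the rest of this section, let $X$ satisfy hypothesis \ref{C1} or \ref{C2} of Theorem~\ref{thm:C}, and let $M=X_k$ with $k\geq1$. Write $D:=C_*(M;\Z\pi)$ and $C:=C_*(E_F;\Z\pi)$. Square brackets denote morphisms in the derived category of $\Z\pi$.

\begin{lemma}\label{lem:DD}
We have $H_i(D\otimes_{\Z\pi}D)=0$ for $i\geq5$.
\end{lemma}

\begin{proof}
In case \ref{C1}, the pair $(M,\partial M)$ is $1$-connected. By duality, $D$ is equivalent to a projective complex in degrees at most $2$, and the claim follows.

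In case \ref{C2}, duality gives $H_{4+j}(D\otimes_{\Z\pi}D)=[D,D[-j]]$. It also gives $H_4(D)=H^0(\pi;\Z\pi)=0$ and $H_3(D)=H^1(\pi;\Z\pi)=0$. So there is a triangle $A[2]\to D\to\Z$, where $A:=\pi_2(M)$. For $j\geq1$ we have $[D,\Z[-j]]=0$, so it suffices to show that $H^m(M;A)=H^m(\pi;A)$ vanishes for $m\leq1$. The triangle gives an exact sequence
\[
0=H^{m-3}(\pi;\Z)\to H^m(\pi;A)\to[\Z,D[m-2]].
\]
The last group is built from subquotients of the groups $H^{m-2+p}(\pi;D_p)$ with $p\leq4$. These vanish, because $D_p$ is finitely generated free and $m-2+p\leq3$.
\end{proof}

\begin{proposition}\label{prop:retract}
There is a chain map $r\colon C\to D$ such that, for any null-homotopy of the composite,
\begin{equation}\label{eq:lagrangian}
D^{6-*}\xrightarrow{r^*}C^{6-*}\simeq C\xrightarrow{r}D
\end{equation}
is a fibre sequence. Moreover $w_2(E_F)=c^*w$.
\end{proposition}

\begin{proof}
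By excision and duality $C_*(E_F,U_+)\simeq C^{6-*}(U_-)$, so there is a triangle
\[
D\xrightarrow{i_+}C\xrightarrow{p}D^{6-*}\to D[1],
\]
in which $p$ is dual to the inclusion $i_-$ of $U_-$. The connecting map lies in $H_5(D\otimes_{\Z\pi}D)=0$. Hence $i_+$ has a retraction $r$, and $p$ restricts to an equivalence on the fibre of $r$. The composite $p\circ r^*$ is dual to $r\circ i_-\simeq r\circ i_+\simeq\Id$. So any lift of $r^*$ to the fibre of $r$ is an equivalence.

It remains to show that $\varepsilon(F)=0$ when $M$ is closed. By Lemma~\ref{lem:DD}, $\pi_6(D\otimes_{\Z\pi}D)^{hC_2}=0$, so $r$ sends the symmetric structure of $E_F$ to zero. This structure encodes cup products and Steenrod squares~\cite{Ran80}. For the generator $z\in H^4(M)$, it follows that $\mathrm{Sq}^2(r^*z)$ and $r^*w_2(M)\cup r^*z$ both vanish on $[E_F]$. Also $r^*w_2(M)=c^*w$, since $r$ preserves the augmentations. The Wu formula now gives
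\[
0=\langle w_2(E_F)\cup r^*z,[E_F]\rangle=\varepsilon(F)\langle a\cup r^*z,[E_F]\rangle=\varepsilon(F).\qedhere
\]
\end{proof}

\section{Detecting the Kirby--Siebenmann class in $L$-theory}\label{sec:L}

The sequence \eqref{eq:lagrangian} suggests that $E_F$ is algebraically null-cobordant. In this section we set up an $L$-theory in which such a null-cobordism forces $c_*(\ks(E_F)\cap[E_F])$ to vanish. We use Poincar\'e $\infty$-categories~\cite{CDH1}, and the localisation theorem that $L$-theory takes Poincar\'e--Verdier sequences to fibre sequences of spectra~\cite[Section~4.4]{CDH2}. We work with chains rather than cochains, so our quadratic functors are covariant.

\subsection{Spin $L$-theory}

Let $\cD$ be the $\infty$-category of finite free chain complexes over $\Z$. Functors on $\cD$ are extended to all complexes by filtered colimits. For a space $Y$, let $\cD(Y)$ be the stable category of local systems of complexes on $Y$ generated by those induced from $\Z$ at a point. Thus $\cD(B\pi)$ consists of the finite free $\Z\pi$-complexes.

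Let $y\mapsto\cQ_y$ be a local system on $Y$ of quadratic functors from $\cD$ to spectra, all with bilinear part the tensor product. It defines a Poincar\'e structure on $\cD(Y)$ by
\[
\cQ_Y(C):=\colim_{y\in Y}\cQ_y(C_y).
\]
An $n$-dimensional Poincar\'e object is an object $C$ with a class in $\pi_n\cQ_Y(C)$ that induces an equivalence $C^{n-*}\simeq C$. The constant system $\cQ^q(C)=(C\otimes C)_{hC_2}$ gives quadratic $L$-theory $\LL^q(Y)$, with $\LL^q(\mathrm{pt})=\LL$ and $\pi_n\LL^q(B\pi)=L_n^h(\Z\pi)$. The constant system $\cQ^v(C)=(C\otimes C)^{hC_2}$ gives visible symmetric $L$-theory. We need a system lying between these two.

Let $\cK:=K(\Z/2,2)$. For $y\in\cK$, let $T_y\simeq\mathrm{MTopSpin}$ be the Thom spectrum of the fibre over $y$ of $w_2\colon\mathrm{BSTop}\to\cK$. The Thom class, followed by the $\Z$-linear extension of the Tate diagonal~\cite{NS18}, gives a natural map
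\[
T_y\otimes_{\mathbb S}C\to\Z\otimes_{\mathbb S}C\to(C\otimes C)^{tC_2}.
\]
Exact functors from $\cD$ to spectra correspond to $\Z$-modules, by evaluation at $\Z$. So this is a map of $\Z$-modules $T_y\otimes_{\mathbb S}\Z\to\Z^{tC_2}$. In degrees at most $3$, the source has only a copy of $\Z$ in degree $0$. The target has $\Z/2$ in every even degree, and the map is onto in degree $0$. Take the functorial Moore--Postnikov factorisation
\[
T_y\otimes_{\mathbb S}\Z\to N_y\xrightarrow{\beta}\Z^{tC_2}
\]
in which the first map is an isomorphism in degrees at most $3$, and $\beta$ is an isomorphism in degrees at least $3$. Define
\[
\cQ_y^{\spn}(C):=(C\otimes C)^{hC_2}\times_{(C\otimes C)^{tC_2}}(N_y\otimes C).
\]
There are then natural fibre sequences
\begin{equation}\label{eq:fibres}
\cQ^q(C)\to\cQ_y^{\spn}(C)\to N_y\otimes C\qquad\text{and}\qquad \Phi_y\otimes C\to\cQ_y^{\spn}(C)\to\cQ^v(C),
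\end{equation}
where $\Phi_y$ is the fibre of $\beta$. Note that $\Phi_y$ has no homotopy above degree $1$. For a space $Y$ over $\cK$, write $\LL^{\spn}(Y)$ for the $L$-theory spectrum of $(\cD(Y),\cQ_Y^{\spn})$, and $\LL_y^{\spn}$ for its value at a point $y$.

On a suspension spectrum, the Tate diagonal is induced by the diagonal of the space. So for each space $S$ the diagonal gives a natural map
\[
T_y\otimes_{\mathbb S}\Sigma^\infty S_+\to\cQ_y^{\spn}(C_*(S)).
\]
Let $E$ be a closed topological $n$-manifold, with a lift of its stable normal bundle to $Y\times_{\cK}\mathrm{BSTop}$. Apply this map to the homotopy fibres of $E\to Y$, and take the colimit over $Y$. The image of the Pontryagin--Thom class of $E$ is a Poincar\'e structure on its chains, refining the symmetric one. The bordism class of this Poincar\'e object is Weiss's flexible signature $\sigma(E)$~\cite{Wei85}. The same construction applies to manifold ads. As for the symmetric signature~\cite{Ran92,LM14}, it therefore defines a map from the bordism spectrum,
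\[
\sigma\colon\colim_{y\in Y}T_y\to\LL^{\spn}(Y),
\]
which is natural in $Y$. The aim of this section is the following result.

\begin{theorem}\label{thm:detect}
Let $\pi$ be admissible, and let $w\colon B\pi\to\cK$ be a map. Let $E$ be a closed topological $6$-manifold with a lift of its normal bundle to $B\pi\times_{\cK}\mathrm{BSTop}$, covering $c\colon E\to B\pi$. If $\sigma(E)=0\in\pi_6\LL^{\spn}(B\pi)$, then $c_*(\ks(E)\cap[E])=0$.
\end{theorem}

\subsection{The assembly map}

For a local system of spectra $R$ on $Y$, write $H_*(Y;R)$ for the homotopy groups of $\colim_YR_y$.

\begin{proposition}\label{prop:assembly}
If $\pi$ is admissible, then the assembly map $H_6(B\pi;\LL^{\spn})\to\pi_6\LL^{\spn}(B\pi)$ is injective after localising at $2$.
\end{proposition}

\begin{proof}
Let $\wh\LL(Y)$ be the cofibre of $\LL^q(Y)\to\LL^{\spn}(Y)$. We claim that its assembly map is an equivalence. Given this, the assembly maps of $\LL^q$ and $\LL^{\spn}$ have the same fibre. So the kernel of the first surjects onto the kernel of the second, and the proposition follows.

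The functor $\wh\LL$ is homotopy invariant, vanishes on the empty space, and commutes with filtered colimits. So it suffices to prove that it has the Mayer--Vietoris property for finite simplicial complexes. Let $Y$ be such a complex, let $\cI$ be its poset of simplices under reverse inclusion, and let $\cS(Y)$ be the category of functors $\cI\to\cD$. For either $\cQ=\cQ^q$ or $\cQ=\cQ^{\spn}$, put
\[
\cQ_{\mathrm{loc}}(\cF):=\colim_{\tau\in\cI}\cQ_\tau(\cF(\tau)).
\]
In the quadratic case this is the usual local theory; see~\cite{Ran92},~\cite{Lur11} and~\cite[Section~6]{CDH1}. The two functors have the same bilinear part, so both are Poincar\'e structures, with the same duality. For a subcomplex $Y'\subseteq Y$, extension by zero $\cS(Y')\to\cS(Y)$ is a Poincar\'e--Verdier inclusion, and the quotient depends only on the closed simplices not contained in $Y'$. By the localisation theorem, both local $L$-theories have the Mayer--Vietoris property.

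Left Kan extension along $\cI\to|\cI|\simeq Y$ is a duality-preserving Verdier projection $\alpha\colon\cS(Y)\to\cD(Y)$. Its right adjoint on ind-categories views a local system as a diagram on $\cI$. Hence the structure that $\cQ_{\mathrm{loc}}$ induces on the quotient is $\cQ_Y$. By \eqref{eq:fibres}, the cofibre of $\cQ^q_{\mathrm{loc}}(\cF)\to\cQ^{\spn}_{\mathrm{loc}}(\cF)$ is
\[
\colim_{\tau\in\cI}N_\tau\otimes\cF(\tau)\simeq\colim_{y\in Y}N_y\otimes(\alpha\cF)_y.
\]
So the two structures agree on the kernel of $\alpha$. By the localisation theorem again, $\wh\LL(Y)$ is naturally equivalent to the cofibre of the map between the two local $L$-theories. This proves the claim.
\end{proof}

\subsection{The coefficients}

Fix $y\in\cK$, and write $N=N_y$ and $L_n^{\spn}=\pi_n\LL_y^{\spn}$. The map $\beta$ is a chain bundle on $N$ in the sense of Weiss. Put
\[
Q^n(N):=\pi_n(N\otimes N)^{hC_2}\qquad\text{and}\qquad\wh Q^n(N):=\pi_n(N\otimes N)^{tC_2}=\pi_n(N\otimes\Z^{tC_2}).
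\]

\begin{theorem}[Weiss~\cite{Wei85}]\label{thm:weiss}
There are long exact sequences
\begin{gather*}
\cdots\to L_n(\Z)\to L_n^{\spn}\to\wh L_n\to L_{n-1}(\Z)\to\cdots,\\
\cdots\to\wh L_n\to Q^n(N)\xrightarrow{J_\beta}\wh Q^n(N)\to\wh L_{n-1}\to\cdots.
\end{gather*}
Here $J_\beta(\varphi)=J(\varphi)-(1\otimes\beta)(\varphi_0)$, where $J$ is the canonical map and $\varphi_0\in H_n(N\otimes N)$ is the underlying class. The composite $L_n^{\spn}\to Q^n(N)$ pushes the symmetric structure of $C$ forward along the map $C\simeq C^{n-*}\to N$.
\end{theorem}

\begin{proposition}\label{prop:coefficients}
After localising at $2$, the map $\sigma\colon\tau_{\leq4}T_y\to\tau_{\leq4}\LL_y^{\spn}$ of Postnikov truncations is a split monomorphism of local systems on $\cK$.
\end{proposition}

\begin{proof}
We first compute $\wh L_n$. Write $N\simeq\Z\oplus N'$, with $N'$ concentrated in degrees at least $4$. Then
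\[
Q^n(N)=Q^n(\Z)\oplus H_n(N')\oplus Q^n(N')\qquad\text{and}\qquad\wh Q^n(N)=\wh Q^n(\Z)\oplus\wh Q^n(N').
\]
Let $n\leq7$. Since $N'\otimes N'$ begins in degree $8$, the map $J_\beta$ restricts to an isomorphism $Q^n(N')\to\wh Q^n(N')$. After cancelling these summands, we are left with
\[
Q^n(\Z)\oplus H_n(N')\to\wh Q^n(\Z).
\]
For $n<0$ this is the isomorphism from the cohomology of $C_2$ to its Tate cohomology. For $n=0$ it is the map $\Z\to\Z/2$ sending $1$ to $1-\beta(1)=0$. For $n>0$ it is $\pi_n(\beta)$, which is an isomorphism except for $n=2$, where it is $0\to\Z/2$. So the only nonzero groups $\wh L_n$ with $n\leq6$ are
\[
\wh L_{-1}=\Z/2,\qquad\wh L_0=\Z,\qquad\wh L_1=\Z/2,
\]
and $\wh L_0$ is generated by the image of $\sigma(\mathrm{pt})$.

Next we show that $L_{-2}(\Z)\to L_{-2}^{\spn}$ is zero. For $C=\Z^2[-1]$, the map $\pi_{-1}(N\otimes C)\to\wh Q^{-1}(C)$ is onto. By \eqref{eq:fibres}, any two quadratic refinements of a skew form on $\Z^2$ therefore define the same class in $\pi_{-2}\cQ_y^{\spn}(C)$. In particular, the form of Arf invariant one becomes hyperbolic.

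The first sequence of Theorem~\ref{thm:weiss} now shows that $L_n(\Z)\to L_n^{\spn}$ is an isomorphism for $n\leq-3$ and for $2\leq n\leq4$, and that
\[
L_{-2}^{\spn}=L_{-1}^{\spn}=0,\qquad L_0^{\spn}=L_0(\Z)\oplus\Z\,\sigma(\mathrm{pt}),\qquad L_1^{\spn}=\Z/2.
\]

The groups $\pi_nT_y$ for $n=1,2,3,4$ are $\Z/2$, $\Z/2$, $0$ and $\Z$. The nonzero ones are generated by $\eta$, $\eta^2$ and the $E_8$ manifold. The $E_8$ manifold has signature $8$, so it maps to a generator of $L_4^{\spn}$. The class $\eta^2$ is the Lie-framed torus, which has a degree one normal map to $S^2$ with Arf invariant one. Its Poincar\'e object is the sum of the quadratic surgery kernel~\cite{Ran80,Wei85} and a structure on $C_*(S^2)$. The augmentation $C_*(S^2)\to\Z$ is a null-cobordism of the latter, because $\pi_2\cQ_y^{\spn}(\Z)=0$ by \eqref{eq:fibres}. Thus $\sigma(\eta^2)\neq0$, and hence also $\sigma(\eta)\neq0$. So $\sigma$ is an isomorphism in degrees $1$ to $4$.

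Finally, $\LL_{(2)}$ is a wedge of Eilenberg--Mac Lane spectra~\cite{TW79}. Let $R$ be the wedge of the summands in degrees $n\leq0$ with $n\neq-2$. The map $\LL\to\LL_y^{\spn}$ is natural in $y$, so we obtain a map of local systems
\[
(T_y)_{(2)}\oplus R\to(\LL_y^{\spn})_{(2)}.
\]
By the computations above, it is an isomorphism on $\pi_n$ for all $n\leq4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
Localise at $2$. By naturality of $\sigma$, the class $\sigma(E)$ is the image of the bordism class of $E$ under
\[
H_6(B\pi;T)\to H_6(B\pi;\LL^{\spn})\to\pi_6\LL^{\spn}(B\pi).
\]
By Proposition~\ref{prop:assembly}, the bordism class maps to zero in the middle group. By Proposition~\ref{prop:coefficients}, it therefore maps to zero in $H_6(B\pi;\tau_{\leq4}T)$.

The product of the Thom class with $\ks\in H^4(\mathrm{BSTop})$ is a map of local systems $T_y\to\Sigma^4H\Z/2$, and it factors through $\tau_{\leq4}T_y$. The induced map $H_6(B\pi;T)\to H_2(\pi;\Z/2)$ sends the bordism class of $E$ to $c_*(\ks(E)\cap[E])$. So this class vanishes.
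\end{proof}

\section{Completing the proof of Theorem \ref{thm:C}}\label{sec:C}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $F$ be a loop on $M=X_k$, with $k\geq1$. In cases \ref{C1}--\ref{C3} we must show that $c_*\KS(F)=0$.

Suppose that \ref{C1} or \ref{C2} holds. By Proposition~\ref{prop:retract} we have $w_2(E_F)=c^*w$. So we may lift the normal bundle of $E_F$ to $B\pi\times_{\cK}\mathrm{BSTop}$, and $\sigma(E_F)$ is defined. We claim that
\[
\pi_6\cQ_{B\pi}^{\spn}(D)=0,\qquad\text{where }D=C_*(M;\Z\pi).
\]
By \eqref{eq:fibres}, the fibre of $\cQ_{B\pi}^{\spn}(D)\to\cQ_{B\pi}^v(D)$ is built from copies of $\Phi_y[p]$ with $p\leq4$, one for each cell of $M$. So it has no homotopy above degree $5$.

The natural map $\cQ_{B\pi}^v(D)\to(D\otimes_{\Z\pi}D)^{hC_2}$ is an equivalence. Indeed, it is an equivalence on bilinear parts. On linear parts, evaluated at $\Z\pi$, it is the map $\Z^{tC_2}\to(\Z\pi)^{tC_2}$, where $C_2$ acts by inversion on $\pi$. This is an equivalence since $\pi$ has no element of order two. By Lemma~\ref{lem:DD}, the spectrum $(D\otimes_{\Z\pi}D)^{hC_2}$ has no homotopy above degree $4$. The claim follows.

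Consequently the map $r\colon C\to D$ of Proposition~\ref{prop:retract} sends the Poincar\'e structure of $E_F$ to zero. Choose a null-homotopy. By \eqref{eq:lagrangian} it makes $r$ into an algebraic null-cobordism, so $\sigma(E_F)=0$. Theorem~\ref{thm:detect} and Lemma~\ref{lem:double} now give $c_*\KS(F)=0$.

Suppose that \ref{C3} holds. Extend $F$ by the identity to the double $\partial(M\times I)$, and extend $c$ using the projection to $M$. The double has $w_2=c^*w$, and the extended loop is based, so it has $\varepsilon=0$. Proposition~\ref{prop:lowdim} gives $c_*\KS(F)=0$.

Finally, let $X$ be closed and let $\pi$ be as in \ref{C3}. By Proposition~\ref{prop:lowdim}, the homomorphism $c_*\KS$ on loops vanishes on the kernel of $\varepsilon$. So each group $c_*\Lambda_k$ has order at most two, and hence so does their increasing union $I(X)$.
\end{proof}

\end{document}
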